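\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\X}{\mathbb X}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\K}{\mathsf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Lip}{\mathrm{Lip}}

\begin{document}

\title{Hydrodynamic limit of the zero range process in general divergence-free environments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the zero range process with an arbitrary nondecreasing jump rate on an arbitrary sequence of bistochastic graphs. Given a L\'evy process that is not compound Poisson, we prove that local equilibrium propagates along the associated nonlinear equation $\partial_t\rho=\A\Phi(\rho)$ if and only if a single time-reversed particle converges to the time reversal of that process. We deduce the quenched diffusive limit in ergodic divergence-free environments on $\Z^d$ under the $\mathcal H_{-1}$ condition, and the quenched Euler limit, shocks included, when the mean drift is nonzero. In particular, we settle the case of every ergodic divergence-free orientation of a strip with any number of lanes. Bal\'azs and Maxey-Hawkins had treated two lanes with no drift.

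The proof uses a functional that combines relative entropy with the basic coupling. Its dissipation orders the discrepancies between two configurations, and this allows a direct comparison with the implicit Euler scheme of the limiting equation.
\end{abstract}

\section{Introduction}

The zero range process keeps its i.i.d.\ stationary distributions in any environment where the incoming and outgoing rates balance at each vertex. Such environments are called \emph{bistochastic} or \emph{divergence-free}. The motion of one particle in them is well studied. Kozma and T\'oth \cite{KT} proved a central limit theorem under the $\mathcal H_{-1}$ condition. T\'oth obtained a quenched version under a stronger moment assumption \cite{T18}, and recently relaxed the ellipticity assumption \cite{T26}.

Much less is known for many particles, where the model is in general both non-reversible and non-gradient. Bal\'azs and Maxey-Hawkins \cite{BMH} proved the diffusive hydrodynamic limit on a randomly oriented two-lane torus, for sublinear jump rates and smooth positive profiles. Their argument rests on a tiling specific to that graph. They left open both wider strips and general divergence-free environments. We know of no other diffusive limit for the zero range process in a non-reversible bistochastic random environment.

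In this paper we show that
\begin{itemize}
\item on any sequence of bistochastic graphs, the hydrodynamic limit is equivalent to the scaling limit of one reversed particle,
\item the quenched diffusive limit holds in every dimension under the $\mathcal H_{-1}$ condition, with degenerate, unbounded and long range rates allowed,
\item the quenched Euler limit holds in every dimension when the mean drift is nonzero,
\item every ergodic divergence-free orientation of a strip falls under one of these two cases.
\end{itemize}
The jump rate may grow arbitrarily fast, and the initial profile is any nonnegative integrable function. At each fixed time we obtain a coupling with the local equilibrium measure that has a vanishing density of discrepancies.

The main new ingredient is the infimal convolution of the $\ell^1$ Wasserstein distance with relative entropy. The Wasserstein part contracts under the dynamics, and the entropy part produces a Dirichlet form. Together they give a microscopic version of the inequality by which B\'enilan \cite{Ben} characterised nonlinear contraction semigroups. No two block estimate, spectral gap or sector condition is used.

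Several earlier results are close to ours. Gon\c calves and Jara \cite{GJ} derived zero range hydrodynamics from one-particle homogenisation, using resolvents as corrected test functions, for symmetric uniformly elliptic rates and a jump rate of linear growth. Faggionato treated conductances on the percolation cluster \cite{F10}, and the exclusion process in very general symmetric environments \cite{F22}. Jara \cite{J} treated symmetric long jumps. Rezakhanlou \cite{R} proved the Euler limit of translation invariant attractive systems on $\Z^d$. Bahadoran, Guiol, Ravishankar and Saada \cite{BGRS} did so in one-dimensional random environments, which overlaps with the one-dimensional case of our Euler limit. Marahrens, Menegaki and Mouhot \cite{MMM} used consistency and stability in the same Wasserstein distance to get rates for the symmetric process in dimensions one and two. We also draw on Yau's relative entropy method \cite{Y}, on the dual form of transport-entropy inequalities \cite{BG}, and on the ordering of discrepancies, which goes back to Liggett \cite{L}.

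We keep the monotonicity of the jump rate, assume finite macroscopic mass, and give no rate of convergence. When the drift is zero and the $\mathcal H_{-1}$ condition fails, our theorem reduces the question to a one-particle problem, which we do not solve.

Section \ref{sc:2} contains the definitions and Section \ref{sc:3} the results. The equivalence is proved in Section \ref{sc:4} and applied to random environments in Section \ref{sc:5}. The one block estimate needed in Section \ref{sc:4} is proved in Section \ref{sc:6}.

\section{Notation and definitions}\label{sc:2}

\textbf{Graphs.} A \emph{bistochastic graph} is a countable set $V$ with rates $c(x,y)\ge0$ such that $c(x,x)=0$ and
\begin{equation}\label{eq:bist}
\sum_y c(x,y)=\sum_y c(y,x)<\infty\qquad\text{for all }x\in V.
\end{equation}
Write $c(B,B')=\sum_{x\in B,y\in B'}c(x,y)$. Then $c(B,B^c)=c(B^c,B)$ for finite $B$. The walk and the reversed walk have generators
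\[
Lf(x)=\sum_y c(x,y)(f(y)-f(x)),\qquad L^*f(x)=\sum_y c(y,x)(f(y)-f(x)),
\]
and we always assume that neither explodes.

Let $\mathsf e_h$ be an independent exponential time of mean $h$. The resolvent $Q_h=(1-hL^*)^{-1}$ is the transition matrix of the reversed walk at time $\mathsf e_h$. It is doubly stochastic, and its transpose is the resolvent of $L$. For finite $\Lambda\subset V$, let $Q_h^\Lambda$ be the resolvent of the reversed walk killed outside $\Lambda$. It increases to $Q_h$ as $\Lambda\uparrow V$. We put $|f|_1=\sum_x|f(x)|$, $f(B)=\sum_{x\in B}f(x)$ and
\[
\En(f)=\frac12\sum_{x,y}c(x,y)(f(y)-f(x))^2 .
\]
For finitely supported $f$, \eqref{eq:bist} gives $\En(f)=-\sum fLf=-\sum fL^*f$.

\textbf{The zero range process.} Throughout, $g:\mathbb N_0\to[0,\infty)$ is nondecreasing with $g(0)=0<g(1)$. The process acts on configurations $\eta\in\mathbb N_0^V$ with finitely many particles, and has generator
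\[
\mathcal LF(\eta)=\sum_{x,y}c(x,y)g(\eta_x)\bigl(F(\eta-\one_x+\one_y)-F(\eta)\bigr)
\]
and semigroup $S_t$. It does not explode, because each particle follows the walk with a bounded time change. In the \emph{killed process}, with semigroup $S^\Lambda_t$, particles outside $\Lambda$ are removed. Its generator is given by the same formula, with $\eta=0$ off $\Lambda$ and $F$ depending only on $\eta|_\Lambda$.

Let $Z(\phi)=\sum_k\phi^k/(g(1)\cdots g(k))$, with radius of convergence $\phi^*$, and let $R(\phi)=\phi Z'(\phi)/Z(\phi)$. Then $R$ is a smooth bijection from $[0,\phi^*)$ to $[0,\infty)$, with $R'>0$ and $R'(0)=1/g(1)$. Put $\Phi=R^{-1}$. For $u:V\to[0,\infty)$, let $\nu_u$ be the product measure with
\[
\nu_u(\eta_x=k)=\frac{\Phi(u_x)^k}{Z(\Phi(u_x))\,g(1)\cdots g(k)} .
\]
Under $\nu_u$ the means of $\eta_x$ and $g(\eta_x)$ are $u_x$ and $\Phi(u_x)$. These measures increase stochastically with $u$; see \cite[Chapter 2]{KL}.

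The Wasserstein distance is $W(\mu,\mu')=\min\E|\eta-\zeta|_1$, the minimum being over couplings. By Kantorovich duality it equals $\sup_{F\in\Lip}(\mu(F)-\mu'(F))$, where $\Lip$ is the set of functions with $F(0)=0$ that are $1$-Lipschitz for $|\cdot|_1$. We have $W(\nu_u,\nu_v)=|u-v|_1$. The basic coupling gives the following standard facts.
\begin{itemize}
\item[\textbf{(B1)}] $S_t$ and $S_t^\Lambda$ preserve $\Lip$ and the stochastic order, and they contract $W$.
\item[\textbf{(B2)}] The killed process lies below the full process and increases to it as $\Lambda\uparrow V$.
\item[\textbf{(B3)}] If $M$ is a constant and $\mu\le\nu_M$ stochastically, then $\mu S_t^\Lambda\le\nu_M$.
\end{itemize}
For \textbf{(B3)}, compare with the killed process in which particles are also created at each $x\in\Lambda$ at rate $\Phi(M)c(\Lambda^c,\{x\})$. That process leaves $\nu_M$ on $\Lambda$ invariant.

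\textbf{Scaling.} Let $\X$ be $\R^d$ or $\mathbb T^d$, and let $\|\cdot\|$ be the norm of $L^1=L^1(\X)$. For each $N$, let $(V_N,c_N)$ be a bistochastic graph whose rates include the speeding up of time. We assume that $V_N$ labels a partition of $\X$ into cells of equal volume $m_N$, whose diameters tend to zero uniformly. Functions and configurations on $V_N$ are identified with step functions, so that $\|f\|=m_N|f|_1$. Let $\Pi_N$ denote averaging over cells, and put
\[
W_N=m_NW,\qquad \En_N=m_N\En,\qquad \nu^N_\rho=\nu_{\Pi_N\rho}.
\]

\textbf{The equation.} Let $Y$ be a L\'evy process on $\R^d$. Let $\A$ be the generator on $L^1$ of the semigroup $f\mapsto\E f(\cdot-Y_t)$, and let $Q_h^\infty=(1-h\A)^{-1}$. The hydrodynamic equation is
\begin{equation}\label{eq:pde}
\partial_t\rho=\A\Phi(\rho).
\end{equation}
For $0\le\rho_0\in L^1$, we write $\rho_t$ for its mild solution, that is, the limit of the implicit Euler scheme (Section \ref{sc:4.2}). For bounded $\rho_0$, this is the usual weak solution when $Y$ is a nondegenerate Brownian motion, and the entropy solution when $Y_t=bt$.

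\textbf{Random environments.} Let $V=\Z^d\times\{1,\dots,n\}$, with $n\ge1$ lanes, and let $\bar x\in\Z^d$ be the position of the vertex $x$. The rates $c$ are random, stationary and ergodic under the shifts of $\Z^d$, and $\mathbf E$ denotes expectation over them. A \emph{stationary field} is a shift covariant function of the environment and of one or two vertices. For such a field we set $\langle f\rangle=\frac1n\sum_{\bar x=0}\mathbf Ef(x)$. Put
\[
s(x,y)=\tfrac12\bigl(c(x,y)+c(y,x)\bigr),\qquad \mathsf b(x)=\sum_yc(x,y)(\bar y-\bar x),\qquad b=\langle\mathsf b\rangle ,
\]
and $\nabla f(x,y)=f(y)-f(x)$. We use the following conditions.
\begin{itemize}
\item[\textbf{(E1)}] Almost surely \eqref{eq:bist} holds and the graph $\{s>0\}$ is connected. Moreover, $\langle\sum_yc(x,y)(1+|\bar y-\bar x|)\rangle<\infty$.
\item[\textbf{(E2)}] $\langle\sum_yc(x,y)|\bar y-\bar x|^2\rangle<\infty$, and the pairs with $\mathbf E[1/s(x,y)]<\infty$ form a connected graph on $V$.
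\item[\textbf{(E3)}] There is $C$ such that $|\langle\mathsf bf\rangle|^2\le C\langle\sum_ys(x,y)\nabla f(x,y)^2\rangle$ for all bounded stationary $f$.
\end{itemize}
Condition \textbf{(E3)} is the $\mathcal H_{-1}$ condition, and it forces $b=0$. The environments of \cite{KT} and \cite{T26} satisfy all three conditions. An example is the randomly oriented Manhattan lattice in $d\ge4$. Here $V_N=V$, and the cells are obtained by cutting each cube $N^{-1}(\bar x+[0,1)^d)$ into $n$ equal slabs.

\section{Results}\label{sc:3}

The first property below is the convergence of the reversed walk to $-Y$, in measure with respect to its starting point. The second is the hydrodynamic limit.
\begin{itemize}
\item[\textbf{(RW)}] $\|Q_h^N\Pi_Nf-Q_h^\infty f\|\to0$ for all $h>0$ and $f\in L^1$.
\item[\textbf{(HL)}] For all $0\le\rho_0\in L^1$ and all initial laws with $W_N(\mu^N,\nu^N_{\rho_0})\to0$,
\[
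\lim_{N\to\infty}\ \sup_{t\le T}\ W_N\bigl(\mu^NS_t^N,\nu^N_{\rho_t}\bigr)=0\qquad\text{for every }T>0 .
\]
\end{itemize}

\begin{theorem}\label{tm:1}
Let $(V_N,c_N)$ be any sequence of bistochastic graphs as above, and let $g$ be nondecreasing with $g(0)=0<g(1)$. Suppose that $Y$ is neither zero nor a compound Poisson process. Then \textbf{(HL)} holds if and only if \textbf{(RW)} holds.
\end{theorem}

On a lattice, bounded cylinder functions are Lipschitz for $|\cdot|_1$. Hence \textbf{(HL)} gives the law of large numbers for their weighted spatial averages, and for the empirical density, at every time.

\begin{theorem}\label{tm:2}
Assume \textbf{(E1)}. For almost every environment the following hold.
\begin{enumerate}
\item[\textbf{(a)}] If $b\ne0$ and $c_N=Nc$, then \textbf{(HL)} holds for $\partial_t\rho+b\cdot\nabla\Phi(\rho)=0$.
\item[\textbf{(b)}] If \textbf{(E2)} and \textbf{(E3)} hold and $c_N=N^2c$, then \textbf{(HL)} holds for
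\[
\partial_t\rho=\tfrac12\nabla\cdot D\nabla\Phi(\rho),
\]
where $D$ is the deterministic positive definite matrix \eqref{eq:D}.
\item[\textbf{(c)}] In case \textbf{(b)} the system need not start in local equilibrium. Let $0\le\rho_0\in L^1$, and suppose that, for $f=1$ and all $f\in C_c(\R^d)$,
\begin{equation}\label{eq:weak}
\lim_{N\to\infty}\E_{\mu^N}\Bigl|\int f\eta-\int f\rho_0\Bigr|=0,\qquad
\lim_{k\to\infty}\limsup_{N\to\infty}\E_{\mu^N}\int(\eta-k)^+=0 .
\end{equation}
Then $W_N(\mu^NS_t^N,\nu^N_{\rho_t})\to0$ for every $t>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:strip}
Let $d=1$, let the rates be bounded and of bounded range, and assume \textbf{(E1)} and \textbf{(E2)}. If $b\neq0$, then Theorem \ref{tm:2}\textbf{(a)} applies. If $b=0$, then \textbf{(b)} and \textbf{(c)} apply. This covers every stationary ergodic divergence-free orientation of a connected, locally finite periodic graph on $\Z\times\{1,\dots,n\}$.
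\end{corollary}

\begin{corollary}\label{co:bmh}
On the two-lane torus of \cite{BMH}, under their ergodicity assumption \textbf{(G1)} alone, \textbf{(HL)} holds almost surely for $\partial_t\rho=\kappa\partial_x^2\Phi(\rho)$, with their constant $\kappa$. For bounded $\rho_0$, the hypothesis on $\mu^N$ follows from relative entropy $o(N)$.
\end{corollary}

Thus \cite[Theorem 3.1]{BMH} holds without the conditions \textbf{(G2)} and \textbf{(SLG)} of that paper, and without smoothness or positivity of the profile.

\section{Combining relative entropy with coupling}\label{sc:4}

\subsection{Outline of proof}

If $u-\tau\A\Phi(u)=v$, then a solution of \eqref{eq:pde} satisfies B\'enilan's inequality
\[
\partial_t\|\rho_t-u\|\le\tau^{-1}\bigl(\|\rho_t-v\|-\|\rho_t-u\|\bigr).
\]
Iterating this shows that $\rho_t$ stays close to the implicit Euler scheme. We prove the same inequality for the particle system, with $u$ and $v$ taken from the scheme \emph{on the graph}. The norm is replaced by a functional $\Psi(\mu_t,u)$ that is close to $W(\mu_t,\nu_u)$. The only geometric property needed is that few vertices lie in small sets with small exit rate. Condition \textbf{(RW)} provides this property, and also the convergence of the scheme.

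From now on $C$ denotes constants that depend only on $g$ and on a density bound $M$, unless stated otherwise. Constants $C_\eps$ may also depend on $\eps$.

\subsection{The implicit scheme}\label{sc:4.2}

Let $\mathcal C_M$ be the set of integrable functions with values in $[0,M]$. In the next lemma, $\A$ is either the L\'evy generator or the generator $L^*$ killed outside a finite set $\Lambda$. In the second case all functions vanish off $\Lambda$, and the equations hold on $\Lambda$. The lemma is an elementary case of the theory in \cite{BS}.

\begin{lemma}\label{lm:scheme}
Let $\tau>0$.
\begin{enumerate}
\item[\textbf{(i)}] For $v\in\mathcal C_M$ there is a unique $u=J_\tau v\in\mathcal C_M$ with $u-\tau\A\Phi(u)=v$.
\item[\textbf{(ii)}] If $u,u'\in\mathcal C_M$, $v=u-\tau\A\Phi(u)$ and $v'=u'-\tau\A\Phi(u')$, then $\|u-u'\|\le\|v-v'\|$.
\item[\textbf{(iii)}] Suppose that $Q_h^{N,\Lambda_N}\Pi_Nf\to Q_h^\infty f$ in $L^1$ for all $h$ and $f$. If $v^N\to v$ in $\mathcal C_M$, then $J_\tau^Nv^N\to J_\tau v$.
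\end{enumerate}
\end{lemma}

\begin{proof}
Choose $0<\alpha<\beta$ with $\alpha\le R'\le\beta$ on $[0,\Phi(M)]$. In terms of $\phi=\Phi(u)$, the equation is
\[
\phi=\beta^{-1}\bigl(1-\tfrac\tau\beta\A\bigr)^{-1}\bigl(v+\beta\phi-R(\phi)\bigr).
\]
The function $\beta\phi-R(\phi)$ is nondecreasing and $(\beta-\alpha)$-Lipschitz. So the right hand side maps $\mathcal C_{\Phi(M)}$ into itself and is a contraction with constant $1-\alpha/\beta$. This proves (i). Each iterate started from $0$ converges as $N\to\infty$, and the contraction constant does not depend on $N$, which proves (iii).

For (ii), the same equation gives
\[
\beta\|\phi-\phi'\|\le\|v-v'\|+\|\beta(\phi-\phi')-(u-u')\|.
\]
The last norm equals $\beta\|\phi-\phi'\|-\|u-u'\|$.
\end{proof}

Call $R(Q_h^\infty f)$, with $f\in\mathcal C_{\Phi(M)}$, a \emph{regular profile}. Regular profiles lie in the domain of $u\mapsto\A\Phi(u)$, and they are dense in $\mathcal C_M$. Parts (i) and (ii) are therefore the range and accretivity conditions of the Crandall--Liggett theorem \cite{CL}. By that theorem, for $\rho_0\in\mathcal C_M$ the limit
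\begin{equation}\label{eq:CL}
\rho_t=\lim_{\tau\to0}J_\tau^{\lceil t/\tau\rceil}\rho_0
\end{equation}
exists in $L^1$, uniformly for bounded $t$, and defines a continuous contraction semigroup. It conserves mass, since $\int\A\phi=0$. It extends by continuity to all $0\le\rho_0\in L^1$.

For bounded $\rho_0$, summing the scheme and using that $\A$ is closed gives
\begin{equation}\label{eq:integrated}
\rho_t-\rho_0=\A\int_0^t\Phi(\rho_r)\dd r .
\end{equation}
So $\rho$ is a bounded integrable weak solution. For a nondegenerate Brownian motion such solutions are unique; see \cite{BC} and \cite[Appendix 2]{KL}. For $\A=-b\cdot\nabla$, the chain rule along lines shows that $u=J_\tau v$ satisfies
\[
|u-k|+\tau\, b\cdot\nabla|\Phi(u)-\Phi(k)|\le|v-k|\qquad\text{for all constants }k\ge0 .
\]
Summing gives Kruzhkov's inequalities, so $\rho$ is the entropy solution, as in \cite{Cr}.

\subsection{The functional $\Psi$ and its time derivative}

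Fix a bistochastic graph and a finite set $\Lambda$. In this subsection all configurations and profiles vanish off $\Lambda$. Let $u\in\mathcal C_M$ and $\phi=\Phi(u)$. Fix $\eps_0\in(0,\frac12]$ with $e^{2\eps_0}\Phi(M)<\phi^*$, and let $0<\eps\le\eps_0$. For a law $\mu$ with finite mean, define
\begin{equation}\label{eq:Psi}
\Psi(\mu,u)=\max_{F\in\Lip}\Bigl\{\mu(F)-\frac1\eps\log\nu_u\bigl(e^{\eps F}\bigr)\Bigr\}.
\end{equation}
This is the dual form of $\inf_{\mu'}\{W(\mu,\mu')+\eps^{-1}H(\mu'|\nu_u)\}$, where $H$ is relative entropy. The maximum is attained, by compactness of $\Lip$ under pointwise convergence and by dominated convergence. Taking $F=0$ shows that $\Psi\ge0$.

Fix a maximiser $F$ and put
\[
\mu'=\frac{e^{\eps F}\nu_u}{\nu_u(e^{\eps F})},\qquad
\gamma_x(\zeta)=F(\zeta+\one_x)-F(\zeta)\in[-1,1],
\]
with $\gamma_x=0$ for $x\notin\Lambda$. The dissipation is
\[
\D=\sum_{x,y}c(x,y)\,\phi_x\,\mu'\bigl[(\gamma_y-\gamma_x)^2\bigr].
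\]
The form of $\nu_u$ gives, for every bounded or nonnegative $G$,
\begin{equation}\label{eq:ibp}
\mu'\bigl[g(\zeta_x)G(\zeta-\one_x)\bigr]=\phi_x\,\mu'\bigl[e^{\eps\gamma_x}G\bigr].
\end{equation}

\begin{lemma}\label{lm:Psi}
\phantom{a}
\begin{enumerate}
\item[\textbf{(i)}] $W(\mu,\mu')=\mu(F)-\mu'(F)$.
\item[\textbf{(ii)}] With $u^\pm=R(e^{\pm\eps}\phi)$, we have $\nu_{u^-}\le\mu'\le\nu_{u^+}$ and $u^+-u^-\le C\eps u$. Hence $W(\mu',\nu_u)\le C\eps|u|_1$.
\item[\textbf{(iii)}] $W(\mu,\mu')\le\Psi(\mu,u)\le W(\mu,\nu_u)\le W(\mu,\mu')+C\eps|u|_1$.
\item[\textbf{(iv)}] Let $(\eta,\zeta)$ be an optimal coupling of $\mu$ and $\mu'$. Almost surely, $\eta_y>\zeta_y$ implies $\gamma_y(\zeta)=1$, and $\eta_z<\zeta_z$ implies $\gamma_z(\zeta-\one_z)=-1$. Moreover,
\begin{equation}\label{eq:order}
\Pb(\eta_y>\zeta_y,\ \eta_z<\zeta_z)\le C\phi_z\,\mu'|\gamma_y-\gamma_z| .
\end{equation}
\end{enumerate}
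\end{lemma}

\begin{proof}
The set $\Lip$ is convex. Differentiating \eqref{eq:Psi} at $F$ in the direction of any $F'\in\Lip$ gives
\begin{equation}\label{eq:foc}
\mu(F'-F)\le\mu'(F'-F),
\end{equation}
which is (i).

The density of $\mu'$ with respect to $\nu_{u^\mp}$ is proportional to $e^{\eps(F(\zeta)\pm|\zeta|_1)}$. This is increasing for the upper sign and decreasing for the lower sign. The Harris inequality for product measures gives the stochastic order in (ii). The bound on $u^+-u^-$ holds because $R$ is smooth and $\phi\le Cu$.

In (iii), the first inequality follows from (i) and $H(\mu'|\nu_u)\ge0$. The second is Jensen's inequality, and the third follows from (ii).

By (i), an optimal coupling has $F(\eta)-F(\zeta)=|\eta-\zeta|_1$ almost surely. Hence $F(\zeta')-F(\zeta)=|\zeta'-\zeta|_1$ for every $\zeta'$ lying coordinatewise between $\zeta$ and $\eta$. The choices $\zeta'=\zeta+\one_y$ and $\zeta'=\zeta-\one_z$ give the two implications in (iv). On the event in \eqref{eq:order}, the choice $\zeta'=\zeta+\one_y-\one_z$ gives $(\gamma_y-\gamma_z)(\zeta-\one_z)=2$. Also $g(\zeta_z)\ge g(1)$ on this event. Now apply \eqref{eq:ibp}.
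\end{proof}

The entropy inequality gives $\Psi(\mu,u)\le H(\mu|\nu_u)/\eps$. By (iii),
\begin{equation}\label{eq:marton}
W(\mu,\nu_u)\le\eps^{-1}H(\mu|\nu_u)+C\eps|u|_1 .
\end{equation}

\begin{lemma}\label{lm:diss}
Let $\mu_0\le\nu_M$, $\mu_t=\mu_0S_t^\Lambda$ and $w=\one_\Lambda L^*\phi$. Then $t\mapsto\Psi(\mu_t,u)$ is Lipschitz. At every $t>0$ where it is differentiable,
\begin{equation}\label{eq:diss}
\partial_t\Psi(\mu_t,u)\le\sum_xw_x\,\mu'(\gamma_x)+\eps|w|_1-\frac\eps4\D\le2|w|_1-\frac\eps4\D ,
\end{equation}
where $\mu'$, $\gamma$ and $\D$ are those associated with $\mu=\mu_t$.
\end{lemma}

\begin{proof}
For $F\in\Lip$ we have $|\mathcal LF(\eta)|\le2\sum_{x\in\Lambda}g(\eta_x)c(\{x\},V)$. By \textbf{(B3)} this bound is uniformly integrable under the laws $\mu_t$. So $t\mapsto\mu_t(F)$ is continuously differentiable, with derivative $\mu_t(\mathcal LF)$ bounded uniformly in $F$. Hence $\Psi$ is Lipschitz in $t$. By Lemma \ref{lm:Psi}(ii), the same differentiability holds for the process started from $\mu'$.

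Let $F$ be the maximiser at time $t$. Using it as a competitor at earlier times gives $\partial_t\Psi\le\mu_t(\mathcal LF)$. By \textbf{(B1)} we may take $F'=S_r^\Lambda F$ in \eqref{eq:foc}. Dividing by $r$, letting $r\downarrow0$ and using \eqref{eq:ibp}, we get
\[
\mu_t(\mathcal LF)\le\mu'(\mathcal LF)=\sum_{x,y}c(x,y)\phi_x\,\mu'\bigl[e^{\eps\gamma_x}(\gamma_y-\gamma_x)\bigr].
\]
Put $p_x=(e^{\eps\gamma_x}-1)/\eps$. Taylor's formula gives $|p_x-\gamma_x|\le\eps$ and
\[
e^{\eps\gamma_x}(\gamma_y-\gamma_x)\le p_y-p_x-\frac\eps4(\gamma_y-\gamma_x)^2 .
\]
Finally, $\sum_{x,y}c(x,y)\phi_x(p_y-p_x)=\sum_xw_xp_x$ by \eqref{eq:bist}.
\end{proof}

\subsection{The one block estimate and the absence of traps}

Let $\mathcal T(\ell,K)$ be the union of all sets $B\subset V$ with $|B|<\ell$ and $c(B,B^c)\le K$. We call these sets \emph{traps}. The next estimate holds on every bistochastic graph, with the notation of the previous subsection.

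\begin{proposition}[One block estimate]\label{pr:block}
Let $u,v\in\mathcal C_M$ satisfy $u-\tau L^*\Phi(u)=v$ on $\Lambda$. For $0<\delta\le1$, integers $\ell\ge2$ and $K>0$,
\[
\sum_x(u_x-v_x)\mu'(\gamma_x)\le\Psi(\mu,v)-\Psi(\mu,u)+C\mathcal R,
\]
where
\[
\mathcal R=\Bigl(\eps+\frac{C_\eps}{\delta\ell}\Bigr)|v|_1+|u\wedge\delta|_1+\bigl(|v|_1-|u|_1\bigr)+(u+v)\bigl(\mathcal T(\ell,K)\bigr)+\frac{\ell^9}{K\delta^3}\bigl(\D+\En(\phi)\bigr).
\]
\end{proposition}

The proof is given in Section \ref{sc:6}.

\begin{lemma}\label{lm:traps}
Assume \textbf{(RW)}, with $Y$ as in Theorem \ref{tm:1}. For all $\ell$, $K$ and compact $\K\subset\X$, the volume of $\K\cap\mathcal T_N(\ell,K)$ tends to zero.
\end{lemma}

\begin{proof}
Put $h=1/(2K)$. We first show that $Y_{\mathsf e_h}$ has no atoms. If $Y$ has a Gaussian part or an infinite L\'evy measure, then $Y_t$ has no atoms for any $t>0$ \cite[Theorem 27.4]{S}. Otherwise $Y_t=bt+Y_t'$, with $b\ne0$ and $Y'$ compound Poisson or zero. The atoms of all the $Y'_t$ lie in one countable set, so a given point is an atom of $Y_t$ for only countably many $t$. This proves the claim, which also passes to the torus.

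Let $x$ belong to a trap $B$. The expected number of exits from $B$ made by the reversed walk before time $\mathsf e_h$ is
\[
h\sum_{y\in B}Q^N_h(x,y)\,c_N(B^c,\{y\})\le hK=\tfrac12 .
\]
Hence $\max_yQ_h^N(x,y)\ge1/(2\ell)$.

Choose a compact set $\K'$ with $Q_h^\infty\one_{\K'}\ge1-1/(4\ell)$ on $\K$. As there are no atoms, we can cover $\K'$ by finitely many open balls $O_i$ with $Q_h^\infty\one_{O_i}\le1/(4\ell)$ everywhere. For large $N$, every cell that meets $\K'$ is contained in some $O_i$. Therefore
\[
\max_yQ_h^N(x,y)\le\max\Bigl\{1-Q_h^N\Pi_N\one_{\K'}(x),\ \max_iQ_h^N\Pi_N\one_{O_i}(x)\Bigr\}.
\]
By \textbf{(RW)}, the right hand side is less than $1/(2\ell)$ outside a subset of $\K$ of vanishing volume.
\end{proof}

\subsection{Proof of Theorem \ref{tm:1}}\label{sc:4.5}

We record two facts. First, the resolvent identity gives $\|Q_h-Q_{h'}\|\le2|h-h'|/h$ in operator norm, also for the killed resolvents. Second, $Q_h^N$ and $Q_h^\infty$ are positive and conserve mass. So by Scheff\'e's lemma, \textbf{(RW)} follows from convergence in $L^1_{\rm loc}$, for rational $h$ and a set of $f$ with dense span.

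\begin{proof}[Proof that \textbf{(RW)} implies \textbf{(HL)}]
\phantom{a}

\textbf{Step 1.} By monotone convergence and a diagonal argument, choose finite sets $\Lambda_N\subset V_N$ such that the hypothesis of Lemma \ref{lm:scheme}(iii) holds. It then also holds for any larger finite sets.

Let $\rho_0=R(Q_h^\infty f)\in\mathcal C_M$ be a regular profile, and put
\[
u_0^N=R\bigl(Q_h^{N,\Lambda_N}\Pi_Nf\bigr),\qquad A=2\|f\|/h .
\]
Then $u_0^N\to\rho_0$ and $\|\one_{\Lambda_N}L_N^*\Phi(u_0^N)\|\le A$. Fix $\tau,T>0$ and let $u_k^N=(J_\tau^N)^ku_0^N$. By Lemma \ref{lm:scheme}, $u_k^N\to u_k:=J_\tau^k\rho_0$, and $\|u_k^N-u_{k-1}^N\|\le\tau A$. It follows that, for all $k\ge0$,
\[
\|\one_{\Lambda_N}L_N^*\Phi(u_k^N)\|\le A,\qquad \En_N(\Phi(u_k^N))\le\Phi(M)A .
\]

\textbf{Step 2.} Let $\mu_t$ be the law of the killed process started from $\nu_{u_0^N}$, and put $\psi_k(t)=m_N\Psi(\mu_t,u_k^N)$. For $k\ge1$, apply Lemma \ref{lm:diss} and Proposition \ref{pr:block} with $u=u_k^N$, $v=u_{k-1}^N$ and $w=(u-v)/\tau$. For almost every $t$,
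\[
\psi_k'\le\frac{\psi_{k-1}-\psi_k}\tau+\eps A+\frac{C}{\tau}m_N\mathcal R-\frac\eps4m_N\D .
\]
Fix $\vartheta>0$ and consider $k\le\lceil T/\tau\rceil$. We choose the parameters in the following order.
\begin{itemize}
\item Take $\eps$ small, so that the terms $\eps A$ and $C\eps\|\rho_0\|/\tau$ are small.
\item Take $\delta$ small, so that every $C\|u_k\wedge\delta\|/\tau$ is small.
\item Take $\ell$ large, so that the term containing $C_\eps/(\delta\ell)$ is small.
\item Take $K$ large, so that the term containing $\En(\phi)$ is small and the multiple of $\D$ in $\mathcal R$ is absorbed by $-\frac\eps4m_N\D$.
\end{itemize}
The two remaining terms of $m_N\mathcal R$ do not depend on $t$, and they vanish as $N\to\infty$. Indeed, $\|u_{k-1}\|=\|u_k\|$, and the trap term vanishes by Lemma \ref{lm:traps} and the $L^1$ convergence of the $u_k^N$. So for large $N$,
\begin{equation}\label{eq:benilan}
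\psi_k'\le\frac{\psi_{k-1}-\psi_k}\tau+\vartheta,\qquad1\le k\le\lceil T/\tau\rceil .
\end{equation}

\textbf{Step 3.} Lemma \ref{lm:Psi}(iii) gives $\psi_k(0)\le k\tau A$, and Lemma \ref{lm:diss} gives $\psi_0(t)\le2At$. Let $P_t$ be Poisson with mean $t/\tau$. The functions
\[
\bar\psi_k(t)=2A\tau\,\E|k-P_t|+\vartheta t
\]
satisfy \eqref{eq:benilan} with equality. They dominate $\psi_k$ when $t=0$ and when $k=0$. By induction on $k$, $\psi_k\le\bar\psi_k$.

Take $k=\lceil t/\tau\rceil$, so that $\tau\E|k-P_t|\le\tau+\sqrt{\tau t}$. Since $\vartheta$ and $\eps$ can be arbitrarily small, Lemma \ref{lm:Psi}(iii) yields
\[
\limsup_{N\to\infty}\ \sup_{t\le T}W_N\bigl(\mu_t,\nu^N_{u_{\lceil t/\tau\rceil}}\bigr)\le2A\bigl(\tau+\sqrt{\tau T}\bigr).
\]
Let $\tau\to0$. By \eqref{eq:CL}, $\sup_{t\le T}W_N(\mu_t,\nu^N_{\rho_t})\to0$.

\textbf{Step 4.} By \textbf{(B2)}, the $W_N$ distance between the killed and full processes is the difference of their mean masses. This tends to $\|\rho_0\|-\|\rho_t\|=0$, uniformly for $t\le T$. So the full process converges as well. Regular profiles, with $M$ varying, are dense among nonnegative integrable functions. Both the particle system and the equation are contractions, so \textbf{(HL)} follows in general.
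\end{proof}

\begin{proof}[Proof that \textbf{(HL)} implies \textbf{(RW)}]
At low density the dynamics is almost linear. Let $f\in\mathcal C_1$, $0<\delta\le1$ and $\rho_0=\delta f$. Fix $h$ and put $h'=h/g(1)$. Start the process killed outside $\Lambda$ from $\nu^N_{\rho_0}$, and define
\[
a(x)=\E\,\eta_{\mathsf e_{h'}}(x),\qquad \tilde a(x)=\E\,g(\eta_{\mathsf e_{h'}}(x))/g(1).
\]
Since $\partial_t\E\eta_t=L_N^*\E g(\eta_t)$ on $\Lambda$, we have $a-hL_N^*\tilde a=\Pi_N\rho_0$ there. Now
\[
|g(k)-g(1)k|\le(g(k)+g(1)k)\one\{k\ge2\},
\]
and the right hand side is increasing in $k$, with $\nu_\delta$-mean at most $C\delta^2$. By \textbf{(B3)}, $|a-\tilde a|\le C\delta^2$ pointwise.

As $\tilde a=Q_h^{N,\Lambda}(\Pi_N\rho_0+\tilde a-a)$, we obtain $|a-Q_h^{N,\Lambda}\Pi_N\rho_0|\le C\delta^2$. Letting $\Lambda\uparrow V_N$, the corresponding function $a_N$ for the full process satisfies
\[
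|a_N-\delta Q_h^N\Pi_Nf|\le C\delta^2 .
\]
In the same way, \eqref{eq:integrated} and $0\le\rho_t\le\delta$ show that $a_\infty=\E\rho_{\mathsf e_{h'}}$ satisfies $|a_\infty-\delta Q_h^\infty f|\le C\delta^2$.

By \textbf{(HL)} and dominated convergence, $a_N\to a_\infty$ in $L^1$. Hence, for compact $\K$,
\[
\limsup_{N\to\infty}\int_\K|Q_h^N\Pi_Nf-Q_h^\infty f|\le C\delta\operatorname{vol}(\K).
\]
Letting $\delta\to0$ proves \textbf{(RW)}.
\end{proof}

\section{Random environments}\label{sc:5}

We use the mass transport identity $\langle\sum_yk(x,y)\rangle=\langle\sum_yk(y,x)\rangle$ for stationary fields $k$ that are nonnegative or summable in mean. Cubes $\K$ have integer corners.

By the ergodic theorem, an integrable stationary field $f$, viewed as a step function at scale $N$, is almost surely locally uniformly integrable and converges weakly in $L^1_{\rm loc}$ to $\langle f\rangle$. Truncating in size and in range gives the following.
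\begin{itemize}
\item[\textbf{(U)}] Let $k\ge0$ be stationary with $\langle\sum_yk(x,y)\rangle<\infty$. Almost surely, $\sum_yk(x,y)e_N(x,y)\to0$ in $L^1(\K)$ whenever the $e_N$ are uniformly bounded and, for each fixed $j$, $\max_{|\bar y-\bar x|\le j}|e_N(x,y)|\to0$ in measure on $\K$.
\end{itemize}
The ergodic theorem is applied below to only countably many fields. The exceptional null set therefore does not depend on $g$ or on the initial data.

\subsection{Euler scaling}

\begin{proof}[Proof of Theorem \ref{tm:2}\textbf{(a)}]
Start the reversed walk $X$ at position $0$ in a uniformly chosen lane. The counting measure is subinvariant, so the mean number of jumps by time $t$ is at most $t\langle\sum_yc(x,y)\rangle$. Thus $X$ does not explode, and the same holds for the forward walk.

The environment and lane seen from $X$ form a stationary process, and this process is ergodic. Indeed, if a bounded stationary field $f$ is invariant, then $f(X_t)$ is a stationary martingale and hence constant in time. So $f$ is constant by connectedness and spatial ergodicity. By mass transport the mean drift of $X$ is $-b$, and the ergodic theorem gives $\bar X_t/t\to-b$ almost surely.

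It follows that the bounded stationary fields
\[
r_j(x)=\sup_{N\ge j}\E_x\Bigl[1\wedge\bigl|N^{-1}(\bar X_{N\mathsf e_h}-\bar x)+b\,\mathsf e_h\bigr|\Bigr]
\]
decrease to zero as $j\to\infty$. By the spatial ergodic theorem, the expectation on the right tends to zero locally in measure, as a step function at scale $N$. Hence $Q_h^N\Pi_Nf\to\E f(\cdot-b\,\mathsf e_h)$ in $L^1_{\rm loc}$ for $f\in C_c(\R^d)$. This gives \textbf{(RW)} with $Y_t=bt$, and Theorem \ref{tm:1} applies.
\end{proof}

\subsection{Diffusive scaling}

The central limit theorems of \cite{KT,T26} hold in probability with respect to the environment. We need \textbf{(RW)} almost surely, so we prove it directly. Harmonic coordinates in these environments appear in \cite{T18,T26}. We combine them with Tartar's method of oscillating test functions, in the following form.

\begin{lemma}\label{lm:crit}
Let $\A=\frac12\nabla\cdot D\nabla$. Suppose that for each $f\in C_c^\infty(\X)$ there are finitely supported functions $\varphi_N\to f$ in $L^1$ such that
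\begin{equation}\label{eq:crit}
\int q_N\,(L_N^*\varphi_N-\A f)\to0
\end{equation}
for all $q_N:V_N\to[-1,1]$ with $\sup_N\En_N(q_N)<\infty$. Then \textbf{(RW)} holds.
\end{lemma}

\begin{proof}
Let $k_N$ be the sign of $Q_h^N\Pi_N(f-h\A f)-\varphi_N$ on the cells meeting a given compact set, and zero elsewhere. Let $q_N=(1-hL_N)^{-1}k_N$. Then $|q_N|\le1$. Also $h\En_N(q_N)\le\|k_N\|$, as one sees by testing the killed equation against its solution and using Fatou's lemma. Now
\[
\int k_N\bigl(Q_h^N\Pi_N(f-h\A f)-\varphi_N\bigr)=\int q_N(f-\varphi_N)+h\int q_N(L_N^*\varphi_N-\A f)\to0 .
\]
So $Q_h^N\Pi_N(f-h\A f)\to f$ in $L^1_{\rm loc}$. The functions $f-h\A f$ are dense in $L^1$, which proves the lemma.
\end{proof}

Under \textbf{(E2)}, any two vertices are joined by a fixed path of edges with $\mathbf E[1/s]<\infty$. Apply the Cauchy--Schwarz inequality along the translates of finitely many such paths, and apply the ergodic theorem to $1/s$. With $c_N=N^2c$, we obtain for large $N$, all $q:V\to\R$ and all $|a|\le1$,
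\begin{equation}\label{eq:comp}
\int_\K|q(z+a)-q(z)|\dd z\le C_\K\bigl(|a|+N^{-1}\bigr)\En_N(q)^{1/2}.
\end{equation}
Thus the sequences $q_N$ in Lemma \ref{lm:crit} are precompact in $L^1_{\rm loc}$. Consequently, any term that is supported in a fixed cube and converges weakly in $L^1$ may be replaced by its limit in \eqref{eq:crit}.

\begin{proof}[Proof of Theorem \ref{tm:2}\textbf{(b)}]
\phantom{a}

\textbf{Step 1.} We construct harmonic coordinates. Let $\mathcal H$ be the Hilbert space of antisymmetric stationary fields $\theta(x,y)$ on $\{s>0\}$, with inner product $(\theta,\theta')=\frac12\langle\sum_ys\,\theta\theta'\rangle$. Let $\mathcal H_0$ be the closure of the gradients $\nabla f$ of bounded stationary fields. Mass transport gives
\[
(\theta,\nabla f)=-\Bigl\langle f\sum_ys(x,y)\theta(x,y)\Bigr\rangle,\qquad(\nabla f,\nabla f)=-\langle fL^*f\rangle .
\]
The drift $\mathsf b^*(x)=\sum_yc(y,x)(\bar y-\bar x)$ satisfies $\mathsf b+\mathsf b^*=2\sum_ys(x,y)(\bar y-\bar x)$. So $\mathsf b^*$ also satisfies \textbf{(E3)}. By the Riesz theorem there is $I\in\mathcal H^d$ with
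\begin{equation}\label{eq:div}
\mathsf b^*(x)=-\sum_ys(x,y)I(x,y).
\end{equation}

We now use Lions' variant of the Lax--Milgram argument. For bounded stationary $f$, define $Gf\in\mathcal H_0$ by
\[
(\theta,Gf)=-\Bigl\langle f\sum_yc(y,x)\theta(x,y)\Bigr\rangle,\qquad\theta\in\mathcal H_0 .
\]
Taking $\theta=\nabla f$ shows that $\|Gf\|_{\mathcal H}\ge\|\nabla f\|_{\mathcal H}$. So $Gf\mapsto\langle\mathsf b^*f\rangle$ is a well defined bounded linear map. Representing it, we find $\theta\in\mathcal H_0^d$ with $\sum_yc(y,x)\theta(x,y)=-\mathsf b^*(x)$.

Since $\theta$ is a limit of gradients and the graph is connected, $\theta=\nabla\Theta$ for some $\Theta:V\to\R^d$. Then $\Xi(x)=\bar x+\Theta(x)$ satisfies $L^*\Xi=0$. Define
\begin{equation}\label{eq:D}
\mathsf a(x)=\sum_yc(y,x)\,\nabla\Xi(x,y)\otimes\nabla\Xi(x,y),\qquad D=\langle\mathsf a\rangle .
\end{equation}

\textbf{Step 2.} By \textbf{(E2)} and Cauchy--Schwarz along a path, for any fixed $x,y$ and any bounded stationary $f$ with values in $\R^d$,
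\begin{equation}\label{eq:path}
\mathbf E|\nabla(\Theta-f)(x,y)|\le C_{x,y}\|\theta-\nabla f\|_{\mathcal H}.
\end{equation}
In particular, increments of $\Theta$ within a lane have mean zero. So $z\cdot\Xi$ is not almost surely constant for any $z\ne0$, and $D$ is positive definite.

Fix a cube $\K$, and let $\Theta_N$ be the mean of $\Theta$ over the cells in $\K$. Apply the $L^1$ Poincar\'e inequality on this box to $\Theta-f$. With the ergodic theorem and \eqref{eq:path}, it gives
\[
\limsup_{N\to\infty}N^{-1}\int_\K|\Theta-\Theta_N|\le C_\K\|\theta-\nabla f\|_{\mathcal H}.
\]
The right hand side can be made arbitrarily small. Hence $\Xi_N=(\Xi-\Theta_N)/N$ satisfies $\Xi_N(x)-\bar x/N\to0$ in measure on $\K$.

\textbf{Step 3.} Let $f\in C_c^\infty(\R^d)$. Choose $\chi\in C_c^\infty(\R^d)$ equal to $1$ within distance $1$ of the support of $f$. Let $\K$ contain all points within distance $1$ of the support of $\chi$. Put
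\[
f_N=f(\Xi_N),\qquad\chi_N(x)=\chi(\bar x/N),\qquad\varphi_N=\chi_Nf_N .
\]
Then $\varphi_N\to f$ in $L^1$. Outside $\K$, only jumps longer than $N/2$ contribute to $L_N^*\varphi_N$. The integral of $|L_N^*\varphi_N|$ there therefore vanishes, by the second moment assumption and \textbf{(U)}. Inside $\K$ we write
\begin{equation}\label{eq:split}
L_N^*\varphi_N(x)=\chi_N(x)L_N^*f_N(x)+N^2\sum_yc(y,x)f_N(y)\bigl(\chi_N(y)-\chi_N(x)\bigr).
\end{equation}
Expand $f$ to second order in the first term. The linear part vanishes because $L^*\Xi=0$. By \textbf{(U)}, the first term equals $\frac12\sum_{i,j}\mathsf a_{ij}(x)\partial_i\partial_jf(\bar x/N)$ up to an error vanishing in $L^1(\K)$. This expression converges weakly to $\A f$.

\textbf{Step 4.} It remains to show that the second term of \eqref{eq:split} does not contribute to \eqref{eq:crit}. Let $Z_N$ be the set of vertices in $\K$ with $|\Xi_N(x)-\bar x/N|>\frac12$. Its volume tends to zero. By Taylor's formula the term equals
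\[
Nf_N(x)\nabla\chi(\bar x/N)\cdot\mathsf b^*(x)+\sum_yc(y,x)\bigl(|\nabla\Xi(x,y)|^2+|\bar y-\bar x|^2\bigr)e_N(x,y),
\]
with $e_N$ uniformly bounded.

Suppose that $x\notin Z_N$ and that $|\bar y-\bar x|$ and $|\nabla\Xi(x,y)|$ are at most $N/8$. Then either $\chi=1$ near both $\bar x/N$ and $\bar y/N$, or $f_N(x)=f_N(y)=0$. In both cases $e_N(x,y)=0$. So the sum over $y$ vanishes in $L^1(\K)$, by \textbf{(U)}.

For the same reason, $k_N=q_Nf_N\nabla\chi(\bar x/N)$ is supported in $Z_N$. By \eqref{eq:div}, summation by parts and Cauchy--Schwarz,
\[
\Bigl|m_NN\sum_xk_N\cdot\mathsf b^*\Bigr|\le\Bigl(m_N\sum_{x\in Z_N}\sum_ys|I|^2\Bigr)^{1/2}\Bigl(m_NN^2\sum_{x\in Z_N}\sum_ys|\nabla k_N|^2\Bigr)^{1/2}.
\]
The first factor tends to zero by uniform integrability. The second is bounded, since
\[
N|\nabla k_N|\le C_{f,\chi}\bigl(N|\nabla q_N|+|\nabla\Xi|+|\bar y-\bar x|\bigr).
\]
This proves \eqref{eq:crit}. Lemma \ref{lm:crit} and Theorem \ref{tm:1} complete the proof.
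\end{proof}

Reversing all rates preserves \textbf{(E1)}--\textbf{(E3)}, so the resolvents of $L_N$ converge as well. Their limit has the same matrix $D$, since they are the transposes of the $Q_h^N$.

\subsection{General initial distributions}

\begin{proof}[Proof of Theorem \ref{tm:2}\textbf{(c)}]
Fix $0<\vartheta<t$. We show that every subsequence has a further subsequence with times $t_N\le\vartheta$ such that
\begin{equation}\label{eq:goal}
W_N(\mu^NS^N_{t_N},\nu^N_{\rho_0})\le18\vartheta+o(1).
\end{equation}
The claim then follows from \textbf{(B1)}, part \textbf{(b)} and the continuity of $t\mapsto\rho_t$.

\textbf{Step 1.} Choose a regular profile $u$ with $\|u-\rho_0\|\le\vartheta$, and a cube $\K$ with $\int_{\K^c}u\le\vartheta$. Let $\eta\sim\mu^N$ and $\xi\sim\nu_M$ be independent. Then
\[
\E(\eta_x-\xi_x)^+\le\E(\eta_x-k)^++\Pb(\xi_x<k)\,\E\eta_x .
\]
By \eqref{eq:weak}, we can choose $M\ge\sup u$ and finite sets $\Lambda_N$ so that $\eta_0=(\eta\wedge\xi)\one_{\Lambda_N}$ satisfies $\E\|\eta-\eta_0\|\le\vartheta$ for large $N$. Enlarge $\Lambda_N$ so that the killed resolvents of both $L_N$ and $L_N^*$ converge.

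Let $u^N\to u$ and $A$ be as in Step 1 of Section \ref{sc:4.5}, and put $\phi=\Phi(u^N)$. Let $\eta_r$, with law $\mu_r$, be the killed process started from $\eta_0$. Fix $\eps$ so small that Lemma \ref{lm:Psi}(ii) gives $W_N(\mu',\nu_{u^N})\le\vartheta$. Below, $C$ may depend on all these choices and on the environment, but not on the parameters $\Gamma$ and $\lambda$ introduced next.

\textbf{Step 2.} Put $\psi(r)=m_N\Psi(\mu_r,u^N)\ge0$. By Lemma \ref{lm:diss},
\[
1+m_N\D_r\le1+\frac4\eps\bigl(2A-\psi'(r)\bigr),
\]
and the integral of the right hand side over $[0,\vartheta]$ is at most $C$. The function $1/r$ is not integrable at $0$. So for each $\lambda>0$ there are times $t_N\le\vartheta$, bounded away from $0$, with
\[
t_N(1+m_N\D_{t_N})\le\lambda .
\]
Pass to a subsequence along which $t_N\to t_*>0$. Let $\Gamma$ be large, take $\lambda\le1/\Gamma$, and put $\alpha=(\Gamma t_*)^{1/2}\le1$.

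Choose at most $C\alpha^{-d}$ smooth functions $\chi_i\ge0$, with supports of diameter at most $\alpha$ meeting $\K$, such that
\[
\one_\K\le\sum_i\chi_i\le1,\qquad\sum_i\|\A\chi_i\|\le C\alpha^{-2}.
\]
Let $\zeta\sim\mu'$ be optimally coupled to $\eta_{t_N}$, and put $\mathsf d=\eta_{t_N}-\zeta$.

\textbf{Step 3.} We compare averages, using corrected test functions as in \cite{GJ}. Let $\chi_i^N$ be the killed resolvent of $L_N$, with $h=1$, applied to $\Pi_N(\chi_i-\A\chi_i)$. Then $\chi_i^N\to\chi_i$ and $\one_{\Lambda_N}L_N\chi_i^N\to\A\chi_i$ in $L^1$, and $\En_N(\chi_i^N)$ is bounded in $N$.

By \textbf{(B3)}, $\E\eta_r(x)\le M$ and $\E g(\eta_r(x))\le\Phi(M)$. So the Dynkin martingale of $\int\chi_i^N\eta_r$ has variance $O(m_N)$, and
\[
\sum_i\E\Bigl|\int\chi_i(\eta_{t_N}-\eta_0)\Bigr|\le Ct_*\alpha^{-2}+o(1)=C/\Gamma+o(1).
\]
Fix $\Gamma$ so that $C/\Gamma\le\vartheta$. Combining this with \eqref{eq:weak}, the choices in Step 1 and the law of large numbers under $\nu_{u^N}$, we get
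\begin{equation}\label{eq:av}
\sum_i\E\Bigl|\int\chi_i\mathsf d\Bigr|\le4\vartheta+o(1).
\end{equation}

\textbf{Step 4.} We show that discrepancies of opposite signs are separated. The variables $\eta_{t_N}(y)$ and $\zeta_z$ have bounded fourth moments. So \eqref{eq:order} gives
\[
\E[\mathsf d_y^+\mathsf d_z^-]\le C\bigl(\phi_z\E|\gamma_y-\gamma_z|\bigr)^{1/2}\le C\bigl(\E|\phi_y\gamma_y-\phi_z\gamma_z|+|\phi_y-\phi_z|\bigr)^{1/2}.
\]
Moreover, $\E\,\En_N(\phi\gamma)+\En_N(\phi)\le C(1+m_N\D_{t_N})\le C\lambda/t_N$. By \eqref{eq:comp} and Cauchy--Schwarz, for large $N$,
\[
\alpha^{-d}\sum_i\iint\chi_i(y)\chi_i(z)\,\E[\mathsf d_y^+\mathsf d_z^-]\dd y\dd z\le C\bigl(\alpha(\lambda/t_*)^{1/2}\bigr)^{1/2}=C(\Gamma\lambda)^{1/4}.
\]
Using $\min(a,a')\le\sqrt{aa'}$ and Cauchy--Schwarz once more,
\[
\sum_i\E\min\Bigl(\int\chi_i\mathsf d^+,\int\chi_i\mathsf d^-\Bigr)\le C(\Gamma\lambda)^{1/8}.
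\]
We choose $\lambda$ so that this is at most $\vartheta$. Together with \eqref{eq:av} and $\E\int_{\K^c}\zeta\le2\vartheta+o(1)$, it gives $\E\int\mathsf d^-\le7\vartheta+o(1)$.

Finally, let $\tilde\eta\ge\eta_{t_N}$ be the full process at time $t_N$, started from $\mu^N$. Then $(\tilde\eta-\zeta)^-\le\mathsf d^-$. Conservation of mass gives $\E\int(\tilde\eta-\zeta)\le2\vartheta+o(1)$. Hence $\E\|\tilde\eta-\zeta\|\le16\vartheta+o(1)$, and \eqref{eq:goal} follows.
\end{proof}

\subsection{Strips}

\begin{proof}[Proof of Corollary \ref{co:strip}]
We must check \textbf{(E3)} when $b=0$. For bounded stationary $f$, mass transport gives
\[
n\langle\mathsf bf\rangle=\mathbf E\sum_{\bar x\le0<\bar y}\bigl(c(x,y)f(x)-c(y,x)f(y)\bigr).
\]
By \eqref{eq:bist}, the flux $\sum_{\bar x\le j<\bar y}(c(x,y)-c(y,x))$ does not depend on $j$. By ergodicity it is almost surely constant, and taking $f=1$ above shows that it equals $nb=0$.

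We may therefore replace $f$ by $f-f(o)$ on the right, where $o$ is a fixed vertex. The result is bounded by a constant times finitely many terms $\mathbf E|f(x)-f(o)|$. Each of these is at most a constant times $\|\nabla f\|_{\mathcal H}$, by \textbf{(E2)} and Cauchy--Schwarz along a path.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:bmh}]
We recall the structure of the graph on $\mathbb T_N\times\{-1,1\}$ from \cite[Section 2]{BMH}. Each edge between neighbouring sites has rate $1$ in exactly one direction. The vertices are grouped into $T_N$ consecutive tiles, each containing one pair of \emph{central} vertices. A central vertex receives one arrow from each of the two adjacent tiles. Any other vertex receives both arrows from its own tile. By \textbf{(G1)}, the number of central pairs among the first $j\le N$ sites is $j/\kappa+o(N)$, uniformly in $j$.

For smooth $f$, put $\varphi_N=f(k/T_N)$ on the $k$-th tile. Then $\varphi_N\to f$ uniformly. With $c_N=N^2c$,
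\[
L_N^*\varphi_N=\kappa^2\one\{\text{central}\}f''+o(1)
\]
uniformly, and this converges weakly to $\kappa f''$. Since $s=\frac12$ on every edge, \eqref{eq:comp} holds. Lemma \ref{lm:crit} gives \textbf{(RW)} with $\A=\kappa\partial_x^2$, and Theorem \ref{tm:1} applies. The last claim of the corollary follows from \eqref{eq:marton}, by letting $N\to\infty$ and then $\eps\to0$.
\end{proof}

\section{One block estimate}\label{sc:6}

We prove Proposition \ref{pr:block}. The blocks are not fixed in advance. They are chosen so that the gradient $\gamma$ is nearly constant on each of them.

\begin{proof}[Proof of Proposition \ref{pr:block}]
Let $(\eta,\zeta,\xi)$ have marginals $\mu$, $\mu'$ and $\nu_v$, with both $(\eta,\zeta)$ and $(\eta,\xi)$ optimally coupled. The functions $\gamma_x$ are evaluated at $\zeta$ unless another argument is shown. Put
\[
\Delta_x=(u_x-v_x)\E\gamma_x+\E|\eta_x-\zeta_x|-\E|\eta_x-\xi_x| .
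\]
Lemma \ref{lm:scheme}(ii) gives $|u|_1\le|v|_1$. By Lemma \ref{lm:Psi}(iii), it is then enough to show that $\sum_x\Delta_x\le C\mathcal R$. The triangle inequality gives the crude bound
\begin{equation}\label{eq:crude}
\Delta_x\le C(u_x+v_x).
\end{equation}
In Steps 1--3 we fix a nonempty set $B\subset\Lambda$ and write
\[
e_B=\sum_{y,z\in B}\E|\gamma_y-\gamma_z|,\qquad r_B=\eps\,(u+v)(B)+C_\eps .
\]

\textbf{Step 1.} We first prove the law of large numbers
\begin{equation}\label{eq:lln}
\E|\zeta(B)-u(B)|+\E|\xi(B)-v(B)|+\E\Bigl(\phi(B)-\sum_{y\in B}g(\zeta_y)\Bigr)^+\le Cr_B .
\end{equation}
By Lemma \ref{lm:Psi}(ii), we can couple $\zeta\ge\zeta^-\sim\nu_{u^-}$ with $\E(\zeta_y-\zeta^-_y)\le C\eps u_y$. The variables $\zeta_y^-$ are independent, with variances at most $Cu_y$. Since $\sqrt a\le\eps a+1/\eps$, this bounds the first term. The second term is bounded in the same way.

For the third term, let $j=\lceil1/\eps\rceil$ and replace $g(\zeta_y)$ by the smaller variable $g(\zeta_y^-)\one\{\zeta_y^-\le j\}$. Its mean is
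\[
e^{-\eps}\phi_y\Pb(\zeta_y^-<j)\ge(1-C\eps)\phi_y,
\]
and its variance is at most $g(j)\phi_y$. These variables are independent, so \eqref{eq:lln} follows.

\textbf{Step 2.} We relate $\gamma$ to the sign of the discrepancies. Let $G_\pm$ be the event that $\pm(\eta_y-\zeta_y)>0$ for some $y\in B$. By \eqref{eq:order},
\begin{equation}\label{eq:both}
\Pb(G_+\cap G_-)\le Ce_B .
\end{equation}
Fix $o\in B$ and put $\bar\gamma=\E\gamma_o$. On $G_+$, some $\gamma_y$ with $y\in B$ equals $1$, by Lemma \ref{lm:Psi}(iv). Hence
\begin{equation}\label{eq:plus}
\bar\gamma\ge2\Pb(G_+)-1-e_B .
\end{equation}

For a bound in the other direction, consider the nonnegative variable
\[
\Sigma=\sum_{y\in B}g(\zeta_y)\bigl(1-\gamma_y(\zeta-\one_y)\bigr).
\]
By \eqref{eq:ibp},
\[
\E\Sigma=\sum_{y\in B}\phi_y\E\bigl[e^{\eps\gamma_y}(1-\gamma_y)\bigr]\le\phi(B)(1-\bar\gamma)+C(r_B+e_B).
\]
On $G_-$, some $z\in B$ has $\zeta_z\ge1$ and $\gamma_z(\zeta-\one_z)=-1$. For $y\ne z$ with $\zeta_y\ge1$,
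\[
\gamma_y(\zeta-\one_y)-\gamma_z(\zeta-\one_z)=F(\zeta-\one_z)-F(\zeta-\one_y)=(\gamma_y-\gamma_z)(\zeta-\one_y-\one_z).
\]
Therefore
\[
\Sigma\ge2\cdot\one_{G_-}\sum_{y\in B}g(\zeta_y)-\frac1{g(1)}\sum_{\substack{y,z\in B\\y\ne z}}g(\zeta_y)g(\zeta_z)\,|\gamma_y-\gamma_z|(\zeta-\one_y-\one_z).
\]
Two applications of \eqref{eq:ibp} bound the mean of the last sum by $Ce_B$. By \eqref{eq:lln}, $\E\Sigma\ge2\phi(B)\Pb(G_-)-C(r_B+e_B)$. Comparing the two bounds on $\E\Sigma$ gives
\begin{equation}\label{eq:minus}
\phi(B)\bigl(\bar\gamma-1+2\Pb(G_-)\bigr)\le C(r_B+e_B).
\end{equation}

\textbf{Step 3.} Define a random sign $\sigma$ as follows. Put $\sigma=1$ on $G_+$, and $\sigma=-1$ on $G_-\setminus G_+$. On the remaining event, put $\sigma=1$ if $u(B)>v(B)$, and $\sigma=-1$ otherwise.

If $u(B)\le v(B)$, then $\E\sigma=2\Pb(G_+)-1$ and we use \eqref{eq:plus}. If $u(B)>v(B)$, then $\E\sigma\ge1-2\Pb(G_-)$ and $(u-v)(B)\le C\phi(B)$, and we use \eqref{eq:minus}. In both cases,
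\begin{equation}\label{eq:sign}
(u-v)(B)\,(\bar\gamma-\E\sigma)\le C(r_B+|B|e_B).
\end{equation}
The definition of $\sigma$ also gives
\begin{align*}
\sum_{y\in B}|\eta_y-\zeta_y|&\le\sigma\bigl(\eta(B)-\zeta(B)\bigr)+2\zeta(B)\one_{G_+\cap G_-},\\
\sum_{y\in B}|\eta_y-\xi_y|&\ge\sigma\bigl(\eta(B)-\xi(B)\bigr).
\end{align*}
Subtract and take expectations. By \eqref{eq:lln} and \eqref{eq:both},
\[
\sum_{y\in B}\bigl(\E|\eta_y-\zeta_y|-\E|\eta_y-\xi_y|\bigr)\le-(u-v)(B)\,\E\sigma+C(r_B+|B|e_B).
\]
Also $\sum_{y\in B}(u_y-v_y)\E\gamma_y\le(u-v)(B)\bar\gamma+Me_B$. With \eqref{eq:sign}, we conclude that
\begin{equation}\label{eq:local}
\sum_{y\in B}\Delta_y\le C\bigl(\eps\,(u+v)(B)+C_\eps+|B|e_B\bigr).
\end{equation}

\textbf{Step 4.} We now choose the blocks. Define a pseudometric $\varrho$ on $V$ by
\[
\varrho(y,z)^2=\E(\gamma_y-\gamma_z)^2+(\phi_y-\phi_z)^2 .
\]
Put $r=\delta\ell^{-4}$, and link $y$ to $z$ if $\varrho(y,z)\le r$. Let $U=\{\phi\ge2\delta\}$ and $U'=\{\phi\ge\delta\}$, which are subsets of $\Lambda$. A linked set with at most $\ell$ elements, meaning one that is connected through these links, has diameter at most $\ell r\le\delta$. If it meets $U$, it is therefore contained in $U'$.

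Take a maximal family of disjoint $\ell$-element subsets of $U'$ with diameter at most $\ell r$. Suppose that $x\in U$ belongs to a linked component with at least $\ell$ vertices. Then $x$ lies in a linked $\ell$-element set, which by maximality meets a member of the family. If $x$ is not yet covered, add it to one such member. The enlarged sets have diameter at most $3\ell r$. Split them into blocks with sizes in $[\ell,2\ell)$.

Each block has $|B|e_B\le(2\ell)^3\cdot3\ell r\le24$. The number of blocks is at most $|U'|/\ell\le C|v|_1/(\delta\ell)$. By \eqref{eq:local}, the blocks together contribute at most
\[
C\Bigl(\eps+\frac{C_\eps}{\delta\ell}\Bigr)|v|_1
\]
to $\sum_x\Delta_x$.

\textbf{Step 5.} On the uncovered vertices we use \eqref{eq:crude}. An uncovered vertex of $U$ lies in a linked component $B\subset U'$ with $|B|<\ell$. The components that are traps contribute at most $C(u+v)(\mathcal T(\ell,K))$. Every other such component satisfies
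\[
Kr^2\le r^2c(B,B^c)\le\sum_{x\in B}\sum_yc(x,y)\varrho(x,y)^2 .
\]
Summed over all $x\in U'$, the right hand side is at most $\D/\delta+2\En(\phi)$. So these components contribute at most
\[
\frac{C\ell}{Kr^2}\bigl(\D/\delta+2\En(\phi)\bigr)\le\frac{C\ell^9}{K\delta^3}\bigl(\D+\En(\phi)\bigr).
\]

It remains to treat the complement of $U$. There $u(U^c)\le C|u\wedge\delta|_1$. Moreover,
\[
\frac{u(U)-v(U)}\tau=\sum_{x\in U,\,y\notin U}\bigl(c(y,x)\phi_y-c(x,y)\phi_x\bigr)\le2\delta\bigl(c(U^c,U)-c(U,U^c)\bigr)=0 .
\]
Hence $v(U^c)\le u(U^c)+|v|_1-|u|_1$. Adding all the contributions gives $\sum_x\Delta_x\le C\mathcal R$.
\end{proof}

\end{document}
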